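# Spectral Invariants And Closing Lemmas For Viscous Fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a smooth closing lemma for the particle paths of the two-dimensional Navier–Stokes equations, when the force can be varied only in finitely many Fourier modes. Four real modes suffice. At every viscosity, for a generic time-periodic force, the periodic particle paths of every solution with the period of the force are dense and equidistribute. As an application, we show that horseshoes are dense and that every non-constant passive scalar has exponentially growing gradient.

## 1. Introduction

In [AI], Asaoka and Irie showed that a typical Hamiltonian surface map has periodic orbits near every point. The $C^1$ version is due to Pugh and Robinson [PR].

**Theorem 1** [AI]. *A $C^\infty$-generic Hamiltonian diffeomorphism of a closed surface has a dense set of periodic points.*

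The proof follows Irie's work on Reeb flows [Ir1]. One perturbs by a bump function in an open set without periodic points. Floer-theoretic spectral invariants detect the bump, and they can only do so if a periodic orbit enters its support. The result now holds for all area-preserving surface maps [CPZ, EH], and has been strengthened to equidistribution [Pr].

Systems arising in geometry and physics rarely permit such local perturbations. Geodesic flows are the classical example, and their smooth closing lemma on surfaces is very recent [G1, G2]. Fluids are another example. The particles of a time-periodic planar incompressible flow move by an area-preserving map, and the dynamics of this map is the subject of Aref's theory of chaotic advection [Ar]. However, one does not get to choose the velocity field. One chooses a few functions of time, and the Navier–Stokes equations determine the rest.

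In this paper, we prove the closing lemma and the genericity of chaotic advection in this setting.

### 1.1. Stirred Fluids

Let $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$, with normalized area measure $m$, and let $S^1=\mathbb R/\mathbb Z$. Let $V$ be the space of smooth real functions on $\mathbb T^2$ with mean zero, and let $X=C^\infty(S^1,V)$. Spaces of smooth functions carry the $C^\infty$ topology. We write
$$K=\Delta^{-1},\qquad \nabla^\perp=(-\partial_2,\partial_1),\qquad \{a,b\}=\nabla^\perp a\cdot\nabla b,\qquad Q(a,b)=\{Ka,b\}+\{Kb,a\}.$$

Fix a viscosity $\nu>0$, a background force $g\in X$ (possibly zero) and a finite-dimensional subspace $E\subset V$. A *control* is an element $u$ of $\mathcal U=C^\infty(S^1,E)$. A *periodic solution* for $u$ is a vorticity $w\in X$ satisfying the Navier–Stokes equations
$$\partial_tw-\nu\Delta w+\{Kw,w\}=g+u.\tag{1}$$
The fluid particles follow the flow $f_t$ of the velocity field $\nabla^\perp Kw$. We call $f=f_1$ the *period map* of $w$.

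**Definition 1.1.** Let $E_0=E$ and $E_{k+1}=E_k+\operatorname{span}Q(E,E_k)$. The space $E$ is *saturating* if $\bigcup_kE_k$ is dense in $V$.

This is the standard bracket condition for degenerate forcing [AS, HM, KNS]. It holds for
$$E=\operatorname{span}\{\cos x_1,\ \sin x_1,\ \cos(x_1+x_2),\ \sin(x_1+x_2)\}.\tag{2}$$
We assume throughout that $E$ is saturating.

**Question 2.** For a generic control, does the period map have dense periodic points? Does it have positive topological entropy?

If arbitrary forces are allowed, then every $w\in X$ is a solution and Theorem 1 applies. For finite-dimensional $E$, the only free parameters are finitely many functions of time, and Theorem 1 gives no information. Neither does approximate controllability [AS], since it uses large controls.

Chaos for Navier–Stokes particle paths is known for *random* forces. Bedrossian, Blumenthal and Punshon-Smith [BBP] proved positivity of the Lagrangian Lyapunov exponent, and exponential growth of passive scalar gradients, under white-in-time forcing. Degenerate noises are treated in [NZZ, CR]. These theorems rely on a continual supply of independent randomness and do not apply to periodic forces. To our knowledge, both parts of Question 2 were open.

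### 1.2. Closing Lemma For Stirred Fluids

Our main result answers the first part of Question 2. We say that the periodic orbits of $f$ *equidistribute* if $m$ is a weak limit of convex combinations of uniform measures on periodic orbits. This implies that the periodic points are dense.

**Theorem 3.** *For a residual set of controls $u\in\mathcal U$, equation (1) has a finite, non-zero number of periodic solutions, and the periodic orbits of each of their period maps equidistribute.*

In particular, an arbitrarily $C^\infty$-small change of the control produces a periodic particle path through any given open set. There is no restriction on the viscosity or on the size of the force. The next result answers the second part.

**Theorem 4.** *For a residual set of controls, the period map of every periodic solution has a dense set of hyperbolic periodic points, and each of them has a transverse homoclinic point. For an open and dense set of controls, every period map has positive topological entropy.*

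As a consequence, we obtain a deterministic counterpart of the gradient growth in [BBP].

**Corollary 5.** *Let $u$ lie in the residual set of Theorem 4 and let $w$ be a periodic solution. For every smooth non-constant solution $\rho$ of $\partial_t\rho+\{Kw,\rho\}=0$, there are $c,\kappa>0$ such that*
$$\|\nabla\rho(t)\|_{L^1}\ge ce^{\kappa t}\qquad\text{for all }t\ge0.$$

### 1.3. Strategy Of Proof

The proof of Theorem 3 has a control step and a spectral step.

**1.3.1. Control Step.** We show that, at a generic control, the infinitesimal variations of the period map are dense among all Hamiltonian variations. By duality, this is a unique continuation statement for an adjoint equation.

*Proof Sketch.* A non-zero adjoint solution that annihilates $E$ yields a relation $\sum_i a_i(t)u_i(t)=b(t)$ between the components of $u$. Any $C^n$ bound on $u$ gives $C^{n+1}$ bounds on the coefficients. The relation therefore bounds one more derivative of some $u_i$ than was assumed, which is impossible on an open set of controls.

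Such relations, and their use with brackets, come from Malliavin calculus for the Navier–Stokes equations [MP, HM]. The closest earlier result is due to Kuksin, Nersesyan and Shirikyan [KNS], who prove linearized controllability along non-smooth "observable" forces. See [NZZ] for the Lagrangian setting. Our Baire argument gives the conclusion for smooth forces, in the spirit of Sussmann's universal inputs [Su].

**1.3.2. Spectral Step.** The control step only approximates a desired variation, and only to first order. This suffices because spectral invariants respond to the *averages* of a variation along periodic orbits, and averages tolerate $C^0$-small errors. Differentiating a Weyl law in this way is an idea of Marques, Neves and Song [MNS], adapted to dynamics by Irie [Ir2] and Prasad [Pr].

### 1.4. Further Questions

The chaos in Theorem 4 is topological. We do not show that a set of particles of positive area has a positive Lyapunov exponent, and it would be interesting to know whether this is generic. We also do not treat solutions of (1) whose minimal period is a proper multiple of the period of the force.

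### Outline

Section 2 covers the basic analysis of periodic solutions. Section 3 extracts the inequality that we need from spectral invariants. Section 4 contains the control step. Theorem 3 is proved in Section 5, and Theorem 4 and Corollary 5 are proved in Section 6.

## 2. Periodic Solutions

In this section, we collect standard facts about equation (1). We write $H^s$ for the Sobolev space of mean-zero distributions on $\mathbb T^2$.

### 2.1. A Priori Bounds

**Lemma 2.1.** *Every control has a periodic solution. If $u$ ranges over a set of controls that is bounded in $C^n(S^1,E)$, then the periodic solutions are bounded in $C^{n+1}(S^1,H^s)$ for every $s$.*

*Proof.* Every solution of (1) satisfies
$$\tfrac12\tfrac{d}{dt}\|w\|_{L^2}^2+\nu\|\nabla w\|_{L^2}^2=\langle g+u,w\rangle .$$
Let $R=\nu^{-1}\sup_t\|g+u\|_{L^2}$. By the Poincaré inequality, the $L^2$-ball of radius $R$ is forward invariant and contains every periodic solution.

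The classical smoothing estimate in two dimensions bounds $\|w(t+1)\|_{H^s}$ in terms of $s$, $\nu$, $\|w(t)\|_{L^2}$ and $\sup_t\|g+u\|_{H^s}$ (see [KS, §2.1]). So the time-one map is a continuous compact self-map of the ball, and Schauder's theorem gives a periodic solution. The same estimate bounds periodic solutions in $C^0(S^1,H^s)$ for every $s$.

Now suppose that $w$ is bounded in $C^j(S^1,H^s)$ for every $s$, where $j\le n$. By (1), the same holds for $\partial_tw$. The lemma follows by induction on $j$. ∎

Bounded subsets of $X$ are precompact. Hence, if $u_i\to u$ in $\mathcal U$, any sequence of periodic solutions for $u_i$ has a subsequence converging in $X$ to a periodic solution for $u$. We refer to this as *compactness of solutions*.

### 2.2. Branches

Let $Y^s$ be the completion of $X$ in the norm
$$\|w\|^2=\sum_{j\in\mathbb Z,\ k\in\mathbb Z^2\setminus0}(|j|+|k|^2)^s\,|\hat w(j,k)|^2.$$
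The operator $A=\partial_t-\nu\Delta$ is an isomorphism $Y^{s+2}\to Y^s$. Parabolic Sobolev spaces of order $s>2$ are algebras, so $Q:Y^{s+1}\times Y^{s+1}\to Y^s$ is bounded for $s\ge3$. Thus the left side of (1) is a smooth map $Y^5\to Y^3$. Its derivative
$$L_wz=Az+Q(w,z)$$
is a compact perturbation of $A$, and so is Fredholm of index zero. A periodic solution is *non-degenerate* if $L_w$ is invertible.

The identity $w=A^{-1}(g+u-\frac12Q(w,w))$ gains one derivative at each use. Therefore solutions in $Y^5$ lie in $X$, and families of solutions that are continuous or smooth in $Y^5$ are so in $X$. In the same way, if $w$ is non-degenerate then $L_w$ is an isomorphism of $X$.

**Definition 2.2.** A *branch* is a continuous map $u\mapsto w^u$ from an open set $\mathcal O\subset\mathcal U$ to $X$, such that $w^u$ is a non-degenerate periodic solution for $u$. Its period maps are denoted by $f^u$.

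By the implicit function theorem, each non-degenerate solution lies on a locally unique branch. A branch is smooth on finite-dimensional affine subspaces, and its derivative in the direction $h\in\mathcal U$ is $L_{w^u}^{-1}h$. Define continuous linear maps
$$\Gamma_w:X\to V,\quad \Gamma_wz=\int_0^1Kz(t)\circ f_t\,dt,\qquad\qquad \Lambda_u=\Gamma_{w^u}L_{w^u}^{-1}:\mathcal U\to V.$$
Since $f_t$ preserves area, variation of constants gives
$$\frac{d}{ds}\Big|_{s=0}f^{u+sh}=Df^u\cdot\nabla^\perp(\Lambda_uh).\tag{3}$$

### 2.3. Four Modes

We recall why the space (2) is saturating (cf. [HM]). After complexifying,
$$Q(e^{ik\cdot x},e^{il\cdot x})=(k_1l_2-k_2l_1)\big(|k|^{-2}-|l|^{-2}\big)e^{i(k+l)\cdot x}.$$
Thus the mode $l$ generates $l\pm(1,0)$ if $l_2\ne0$ and $|l|\neq1$. It generates $l\pm(1,1)$ if $l_1\ne l_2$ and $|l|^2\ne2$.

From $(1,1)$ we reach $(0,1)$, then $(1,2)$, and then every $l$ with $l_2\ge2$. Subtracting $(1,1)$ gives the remaining modes with $l_2=1$. Subtracting it again gives $(l_1,0)$ for $l_1>0$. The symmetry $l\mapsto-l$ gives all other non-zero modes.

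## 3. Spectral Invariants

In this section, we bound the mean of a variation of Hamiltonians by its averages along periodic orbits.

### 3.1. The Weyl Law

Let $\omega=dx_2\wedge dx_1$ and $H\in C^\infty(S^1\times\mathbb T^2)$. The field $\partial_t+\nabla^\perp H$ spans the kernel of $\omega+dH\wedge dt$. We call its closed orbits the closed orbits of $H$.

An *orbit set* of degree $d$ is a finite sum $\alpha$ of closed orbits, with repetitions allowed, that is homologous to $d\,(S^1\times\{0\})$. Given a 2-chain $Z$ with $\partial Z=\alpha-d\,(S^1\times\{0\})$, set
$$\mathcal A_H(\alpha,Z)=\frac1d\Big(\int_Z\omega+\int_\alpha H\,dt\Big).$$
Changing $Z$ changes this number by a multiple of $4\pi^2/d$.

**Theorem 3.1** [CPZ, EH]. *For a sequence of integers $d\to\infty$, there are functions $c_d:C^\infty(S^1\times\mathbb T^2)\to\mathbb R$ with the following properties.*

- (a) *(Spectrality) $c_d(H)=\mathcal A_H(\alpha,Z)$ for some orbit set $\alpha$ of degree $d$ and some $Z$.*
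- (b) *(Continuity) $|c_d(H)-c_d(H')|\le\sup|H-H'|$.*
- (c) *(Weyl Law) $c_d(H)-c_d(H')\to\iint(H-H')\,dm\,dt$ as $d\to\infty$.*

These are the spectral invariants of periodic Floer homology for the identity class of the torus, divided by the degree. The non-vanishing theorem that provides them and the Weyl law are [CPZ, Theorems 1.4 and 1.5].

### 3.2. Averages Along Orbits

Call $H$ *$d$-non-degenerate* if the first $d$ iterates of its time-one map have only non-degenerate fixed points. We use a standard transversality fact (cf. [Me, Pr]): every smooth path of Hamiltonians can be $C^\infty$-approximated by paths that are $d$-non-degenerate at almost every parameter.

**Proposition 3.2.** *Let $H_s$, for $s\in[0,\delta]$, be a smooth path of Hamiltonians. Suppose that, for every $s$, the time average of $\partial_sH_s$ along every closed orbit of $H_s$ is at most $a$. Then*
$$\iint(H_\delta-H_0)\,dm\,dt\le a\delta .$$

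*Proof.* Fix $d$ and $\epsilon>0$. Choose a nearby path $H'_s$ that is $d$-non-degenerate for almost every $s$, with $\sup|H_s'-H_s|\le\epsilon$. As $H'\to H$, closed orbits of period at most $d$ subconverge to closed orbits of the original path. So we may assume that the averages of $\partial_sH_s'$ along such orbits are at most $a+\epsilon$.

By continuity, $c(s)=c_d(H'_s)$ is Lipschitz. Let $s_0$ be a parameter where $c$ is differentiable and $H'_{s_0}$ is $d$-non-degenerate. Near $s_0$, the orbit sets of degree $d$ form finitely many smooth families. By spectrality, near $s_0$ the graph of $c$ lies in the union of the graphs of finitely many smooth functions $s\mapsto\mathcal A_{H'_s}(\alpha_s,Z_s)$. One of these agrees with $c$ along a sequence of parameters $s_i\to s_0$ with $s_i\neq s_0$. Closed orbits are critical points of the action, so
$$c'(s_0)=\frac1d\int_{\alpha_{s_0}}\partial_sH'_s\big|_{s=s_0}\,dt\le a+\epsilon .$$
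Integrating gives $c_d(H_\delta)-c_d(H_0)\le(a+\epsilon)\delta+2\epsilon$. Now let $\epsilon\to0$, then let $d\to\infty$ and apply the Weyl law. ∎

## 4. Analysis Of The Adjoint Equation

In this section, we prove that $\Lambda_u$ has dense image for generic $u$.

**Setup 4.1.** Fix a basis $e_1,\dots,e_q$ of $E$. A *word* is one of the $e_j$, or $Q(e_j,e)$ for a shorter word $e$. There are countably many words, and their span is dense in $V$.

Let $w$ be a periodic solution and let $J\subset\mathbb R$ be a compact interval of positive length. An *adjoint pair* along $w$ on $J$ is a pair of continuous maps $\varphi,\sigma:J\to H^{-r}$, for some $r$, such that for all $e\in V$,
$$\frac d{dt}\langle\varphi,e\rangle=\langle\varphi,-\nu\Delta e+Q(w,e)\rangle-\langle\sigma,Ke\rangle,\qquad \frac d{dt}\langle\sigma,e\rangle=\langle\sigma,\{Kw,e\}\rangle.\tag{4}$$

**Definition 4.2.** A control $u$ is *observable* if the following holds for each of its periodic solutions and each $J$: an adjoint pair such that $\varphi(t)$ annihilates $E$ for all $t\in J$ is zero.

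Let $\mathcal T\subset\mathcal U$ be the dense subspace of trigonometric polynomials in $t$, and set
$$\mathcal R=\{u\in\mathcal U: u+h\text{ is observable for every }h\in\mathcal T\}.$$
Note that $\mathcal R+\mathcal T=\mathcal R$.

**Proposition 4.3.** *The set $\mathcal R$ is residual in $\mathcal U$.*

### 4.1. Gaining A Derivative

**Lemma 4.4.** *Fix $n,N\in\mathbb N$, an interval $J$ and $e\in V$. Consider a set of controls $u=\sum u_ie_i$ that is bounded in $C^n$. For each, take a periodic solution $w$ and an adjoint pair along $w$ on $J$ such that*
$$\sup_J\big(\|\varphi\|_{H^{-N}}+\|\sigma\|_{H^{-N}}\big)\le N\qquad\text{and}\qquad\langle\varphi,e\rangle\equiv0.\tag{5}$$
*Then the functions $a_i=\langle\varphi,Q(e_i,e)\rangle$ and $b=\sum_iu_ia_i$ are uniformly bounded in $C^{n+1}(J)$.*

*Proof.* By Lemma 2.1, $w$ is bounded in $C^{n+1}(S^1,H^s)$ for every $s$. Equation (4) expresses $(\dot\varphi,\dot\sigma)$ as an operator applied to $(\varphi,\sigma)$. This operator loses at most two spatial derivatives and depends affinely on $w(t)$. Differentiating (4) repeatedly, we find that $(\varphi,\sigma)$ is bounded in $C^{n+2}(J,H^{-r})$ for some $r=r(n,N)$. This bounds the $a_i$.

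Put $R=-\nu\Delta e+Q(w,e)$. Since $\langle\varphi,e\rangle\equiv0$, equation (4) gives $\langle\varphi,R\rangle=\langle\sigma,Ke\rangle$. Differentiating once more,
$$\langle\dot\varphi,R\rangle+\langle\varphi,Q(\partial_tw,e)\rangle=\langle\dot\sigma,Ke\rangle .$$
Substituting (1) for $\partial_tw$, we obtain
$$b=\langle\varphi,Q(u,e)\rangle=\langle\dot\sigma,Ke\rangle-\langle\dot\varphi,R\rangle-\big\langle\varphi,Q(g+\nu\Delta w-\{Kw,w\},e)\big\rangle .$$
Every term on the right is bounded in $C^{n+1}(J)$. ∎

### 4.2. Generic Observability

*Proof of Proposition 4.3.* Let $\mathcal T_N\subset\mathcal T$ be the compact set of trigonometric polynomials whose degree and supremum norm are at most $N$. Fix a word $e$, an index $j$, an interval $J$ with rational endpoints and $N\in\mathbb N$.

Let $\mathcal Z=\mathcal Z(e,j,J,N)$ be the set of controls $u$ for which there exist $h\in\mathcal T_N$, a periodic solution $w$ for $u+h$, and an adjoint pair along $w$ on $J$ satisfying (5) and
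$$|\langle\varphi,Q(e_j,e)\rangle|\ge1/N\quad\text{on }J.\tag{6}$$

*Step 1 – $\mathcal Z$ is closed.* Take a convergent sequence in $\mathcal Z$. After passing to a subsequence, the corresponding $h$ converge, and so do the corresponding $w$ by compactness of solutions. The adjoint pairs are bounded in $H^{-N}$ and, by (4), uniformly Lipschitz in $H^{-N-2}$. By Arzelà–Ascoli, a subsequence converges in $C^0(J,H^{-N-2})$. Conditions (4), (5) and (6) pass to the limit.

*Step 2 – $\mathcal Z$ has empty interior.* Otherwise, $\mathcal Z$ contains all controls that are $C^n$-close to some $u$, for some $n$. In particular, for all large integers $\lambda$, it contains
$$u+\lambda^{-n-1/2}\sin(2\pi\lambda t)\,e_j.$$
Let $v^\lambda$ be the sum of this control and the corresponding element of $\mathcal T_N$. The controls $v^\lambda$ are bounded in $C^n$, so Lemma 4.4 applies to them. Their components $v_i^\lambda$ with $i\ne j$ are bounded in $C^{n+1}$. By (6), the remaining component
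$$v_j^\lambda=\frac1{a_j}\Big(b-\sum_{i\ne j}v_i^\lambda a_i\Big)$$
is bounded in $C^{n+1}(J)$ as well. But the supremum over $J$ of its derivative of order $n+1$ grows like $\lambda^{1/2}$. This is a contradiction.

*Step 3 – Conclusion.* Let $u$ lie outside the countably many sets $\mathcal Z(e,j,J,N)$, and let $h\in\mathcal T$. Take an adjoint pair along a periodic solution for $u+h$, with $\varphi$ annihilating $E$.

We claim that $\langle\varphi,e\rangle\equiv0$ for every word $e$. Suppose that this holds for $e$ and fails for $Q(e_j,e)$. Then (5) and (6) hold on some rational subinterval $J$ for all large $N$. Thus $u\in\mathcal Z(e,j,J,N)$ for large $N$, which we excluded. The claim follows by induction on the length of the word.

Since $E$ is saturating, $\varphi=0$. Then (4) gives $\langle\sigma,Ke\rangle=0$ for all $e\in V$, so $\sigma=0$. Hence $u\in\mathcal R$. ∎

### 4.3. Dense Variations

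**Proposition 4.5.** *If $w$ is a periodic solution for an observable control, then the map*
$$X\times\mathcal U\to X\times V,\qquad(z,h)\mapsto(L_wz-h,\ \Gamma_wz)$$
*has dense image.*

*Proof.* By Hahn–Banach, it suffices to show that $\varphi\in X'$ and $\sigma_0\in V'$ vanish whenever
$$\langle\varphi,L_wz-h\rangle=\langle\sigma_0,\Gamma_wz\rangle\qquad\text{for all }z,h.\tag{7}$$
Define $\sigma(t)$ by $\langle\sigma(t),e\rangle=\langle\sigma_0,e\circ f_t\rangle$. It is continuous in some $H^{-r}$ and satisfies the second equation in (4). Taking $h=0$ and $z=\chi(t)e$, with $\chi$ supported in $(0,1)$, shows that the first equation in (4) holds on $(0,1)$ in the sense of distributions.

The distribution $\varphi$ lies in $H^{-a}(S^1,H^{-r})$ for some integer $a\ge0$, after increasing $r$. The equation improves this to $H^{-a+1}_{\rm loc}((0,1),H^{-r-2})$. After finitely many such steps, $\varphi$ is continuous on $(0,1)$ with values in a Sobolev space. So $(\varphi,\sigma)$ is an adjoint pair on each compact subinterval of $(0,1)$.

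Taking $z=0$ in (7) shows that $\varphi(t)$ annihilates $E$. By observability, $\sigma$ vanishes on $(0,1)$, and so $\sigma_0=0$. The right side of (7) is now zero, so the same argument shows that $(\varphi,0)$ is an adjoint pair on every compact interval of $\mathbb R$. Hence $\varphi=0$. ∎

**Corollary 4.6.** *For every branch over $\mathcal O$ and every $u\in\mathcal O\cap\mathcal R$, the map $\Lambda_u$ has dense image. In particular, if $\ell:V\to\mathbb R^k$ is a continuous linear surjection, then $\ell\circ\Lambda_u$ is surjective.*

*Proof.* Write $w=w^u$. Given $G\in V$, choose $(z_i,h_i)$ with $L_wz_i-h_i\to0$ and $\Gamma_wz_i\to G$. Then
$$\Lambda_uh_i=\Gamma_wz_i-\Gamma_wL_w^{-1}(L_wz_i-h_i)\to G.\qquad∎$$

The next corollary uses the Sard argument that Foias and Temam [FT] applied to steady states.

**Corollary 4.7.** *The set $\mathcal U_{\rm reg}$ of controls whose periodic solutions are all non-degenerate is open and dense. Near each point of $\mathcal U_{\rm reg}$, the periodic solutions form finitely many branches.*

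*Proof.* Openness and the last claim follow from compactness of solutions and the implicit function theorem.

For density, let $u\in\mathcal R$ and let $w$ be a periodic solution. The image of $L_w:Y^5\to Y^3$ is closed and has finite codimension. Its sum with $\mathcal U$ is dense by Proposition 4.5. So there is a finite-dimensional subspace $P\subset\mathcal U$ with $\operatorname{im}L_w+P=Y^3$. This condition is open in $w$. By compactness of solutions, a single $P$ works for all periodic solutions for $u+p$, where $p\in P$ is small.

The pairs $(w,p)$ consisting of a small $p\in P$ and a periodic solution for $u+p$ therefore form a smooth manifold of dimension $\dim P$. If $p$ is a regular value of its projection to $P$, then $P\subset\operatorname{im}L_w$ for each $w$ over $p$. So $L_w$ is surjective, and hence invertible. By Sard's theorem, such $p$ exist arbitrarily close to $0$. ∎

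## 5. Equidistribution For Stirred Fluids

In this section, we prove Theorem 3. The space $\mathcal U$ is second countable. So by Corollary 4.7, all periodic solutions over $\mathcal U_{\rm reg}$ lie on countably many branches. It therefore suffices to prove our genericity statements for a single branch over an open set $\mathcal O$. We fix one for the rest of the paper.

### 5.1. Perturbing A Periodic Orbit

**Lemma 5.1.** *Let $u\in\mathcal O\cap\mathcal R$, and let $x$ have minimal period $k$ for $f^u$. There is a finite-dimensional subspace $P\subset\mathcal U$ such that*
$$p\mapsto\big((f^{u+p})^k(x),\ D(f^{u+p})^k(x)\big)\in\mathbb T^2\times SL_2(\mathbb R)$$
*is a submersion at $0\in P$.*

*Proof.* By (3), the derivative in the direction $h$ is $\ell(\Lambda_uh)$, where $\ell$ is a continuous linear map on $V$. Let $G$ be a function supported near $x$, away from the rest of its orbit. After subtracting the mean of $G$, the vector $\ell(G)$ is the variation obtained by precomposing $(f^u)^k$ with the flow of $\nabla^\perp G$. The 1-jet of $\nabla^\perp G$ at $x$ can be any element of $\mathbb R^2\oplus\mathfrak{sl}_2$. Thus $\ell$ is surjective, and Corollary 4.6 applies. ∎

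Call an orbit of minimal period $k$ *transverse* if $\operatorname{tr}Df^k\ne2$ along it. Transverse orbits persist under perturbation. By Lemma 5.1, at a control in $\mathcal O\cap\mathcal R$ every periodic orbit is a limit of transverse orbits of the same period for nearby controls.

### 5.2. Proof Of Theorem 3

Existence and generic finiteness of periodic solutions follow from Lemma 2.1 and Corollary 4.7. For $\theta\in V$, let $\mathcal Z_\theta$ be the set of $u\in\mathcal O$ such that $\theta$ has average at most $-1$ on every transverse periodic orbit of $f^u$. This set is closed in $\mathcal O$.

*Step 1 – $\mathcal Z_\theta$ has empty interior.* Suppose that it contains a non-empty open set $\mathcal O'$. By §5.1, for $u\in\mathcal O'\cap\mathcal R$ the average of $\theta$ is at most $-1$ on *every* periodic orbit of $f^u$.

Fix $u\in\mathcal O'\cap\mathcal R$. By Corollary 4.6 and the density of $\mathcal T$, there is an $h\in\mathcal T$ with $\sup|\Lambda_uh-\theta|<1/4$. Choose $\delta>0$ such that
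$$u+sh\in\mathcal O'\qquad\text{and}\qquad\sup|\Lambda_{u+sh}h-\theta|<1/2\qquad\text{for }s\in[0,\delta].$$
Each $u+sh$ lies in $\mathcal R$, since $\mathcal R+\mathcal T=\mathcal R$.

Consider the path of stream functions $H_s=Kw^{u+sh}$. By the definition of $\Lambda$, the time average of $\partial_sH_s$ along a closed orbit of $H_s$ equals the average of $\Lambda_{u+sh}h$ over the corresponding orbit of $f^{u+sh}$. It is therefore at most $-1/2$. Each $H_s$ has mean zero, so Proposition 3.2 gives
$$0=\iint(H_\delta-H_0)\,dm\,dt\le-\delta/2.$$
This is a contradiction.

*Step 2 – Separation.* Let $\Theta\subset V$ be countable and dense. By Step 1, a residual set of $u\in\mathcal O$ lies outside $\bigcup_{\theta\in\Theta}\mathcal Z_\theta$. For such a control, suppose that $m$ is not in the closed convex hull of the periodic orbit measures of $f^u$. By Hahn–Banach, some continuous function with mean zero has average at most $-2$ on every periodic orbit. Approximating it uniformly within $1$ by some $\theta\in\Theta$ gives $u\in\mathcal Z_\theta$, which we excluded. Hence the periodic orbits of $f^u$ equidistribute. ∎

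## 6. Horseshoes For Stirred Fluids

In this section, we prove Theorem 4 and Corollary 5.

### 6.1. Generic Conditions

Consider the following conditions on an area-preserving diffeomorphism $f$ of $\mathbb T^2$.

- **(K1)** For every $k$, all fixed points of $f^k$ are non-degenerate.
- **(K2)** Stable and unstable manifolds of hyperbolic periodic points meet transversely.
- **(K3)** The first Birkhoff coefficient of every elliptic periodic point is non-zero.

The classical proof that these conditions are generic [Ro] only needs finitely many first-order variations at a time. Corollary 4.6 supplies them.

**Proposition 6.1.** *For a residual set of $u\in\mathcal O$, the map $f^u$ satisfies (K1)–(K3).*

*Proof.* Each condition is a countable intersection of open conditions, which we show to be dense. Since $\mathcal R$ is dense, we may assume that $u\in\mathcal R$ before each perturbation. We write $f=f^u$.

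**(K1).** Let $\mathcal N_k\subset\mathcal O$ be the open set where $f,\dots,f^k$ have only non-degenerate fixed points, with $\mathcal N_0=\mathcal O$. Let $u\in\mathcal N_{k-1}$. There are finitely many orbits of minimal period less than $k$, and they persist. Applying Lemma 5.1 to each in turn, we arrange that none of their eigenvalues is a $k$th root of unity.

The fixed points of $f^k$ of lower period are now non-degenerate, and hence isolated. So those of minimal period $k$ form a compact set. By Lemma 5.1 and compactness, there is a finite-dimensional $P\subset\mathcal U$ such that
$$(x,p)\mapsto\big(x,(f^{u+p})^k(x)\big)$$
is transverse to the diagonal for small $p\in P$. By Sard's theorem, $u+p\in\mathcal N_k$ for almost every small $p$. By induction, each $\mathcal N_k$ is dense.

**(K2).** Fix $k,R\in\mathbb N$ and work in $\mathcal N_{2k}$. Consider the compact arcs of radius $R$ in the stable and unstable manifolds of the finitely many hyperbolic points of period at most $k$. Transversality of these arcs is an open condition.

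Let $x$ be a point of tangency, with common tangent vector $\xi\neq0$. Under the variation $Df\cdot\nabla^\perp G$, the two curves separate at $x$ at a rate proportional to the Melnikov sum
$$M(G)=\sum_{n\in\mathbb Z}dG\big(Df^n(x)\xi\big).$$
The vectors $Df^n(x)\xi$ decay exponentially as $n\to\pm\infty$, so $M$ is continuous on $V$. The point $x$ is non-periodic and isolated in its orbit, so a bump function at $x$ shows that $M\neq0$. By Corollary 4.6, $M\circ\Lambda_u\ne0$.

By compactness, there is a finite-dimensional $P$ such that the families of slightly longer open arcs, parametrized by small $p\in P$, are transverse as families. Sard's theorem then gives density.

**(K3).** On $\mathcal N_{4k}$, the first Birkhoff coefficient of an elliptic point $x$ of minimal period $k$ is a smooth function of the 3-jet of $f^k$ at $x$. Its first variation is thus a continuous linear functional of $G=\Lambda_uh$. Take linear symplectic coordinates $y$ at $x$ in which $Df^k(x)$ is a rotation. The functional is non-zero on a bump function equal to $|y|^4$ near $x$. By Corollary 4.6, non-vanishing of the coefficient is an open and dense condition. ∎

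### 6.2. Homoclinic Points

We use the torus case of a theorem of Le Calvez and Sambarino. Generic existence of homoclinic points on the torus goes back to Oliveira [Ol].

**Theorem 6.2** [LS]. *Let $f$ be a smooth diffeomorphism of $\mathbb T^2$ that preserves the area form, has infinitely many periodic points and satisfies (K1) and (K2). Suppose also that the following holds.*

- **(Z)** *Every neighborhood of an elliptic periodic point contains a closed disk around that point, bounded by finitely many arcs of the stable and unstable manifolds of a hyperbolic periodic point.*

*Then every hyperbolic periodic point of $f$ has a transverse homoclinic point.*

Condition (Z) originates in [Ze]. We recall the standard way to verify it.

**Lemma 6.3.** *Conditions (K1)–(K3) imply (Z). They also imply that every elliptic periodic point is a limit of hyperbolic periodic points.*

*Proof.* Let $x$ be elliptic of period $k$. By (K1) and (K3), $f^k$ is a monotone twist map near $x$ in the polar coordinates of its Birkhoff normal form. By Moser's theorem [Mo], every neighborhood of $x$ contains an invariant annulus around $x$ whose boundary curves have different rotation numbers.

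Choose a rational number between these rotation numbers. By (K1), the corresponding minimizing periodic orbits in the annulus are hyperbolic and finite in number. Their lifts to the universal cover are totally ordered, and neighboring lifts are joined by heteroclinic orbits [Ba]. So there is a finite heteroclinic chain from a lifted point $\tilde z$ to its deck translate $\tilde z+1$. By (K2) and the inclination lemma, $W^u(\tilde z)$ meets $W^s(\tilde z+1)$.

Projecting, we obtain an essential loop in the annulus made of an unstable arc and a stable arc of $z$. By (K2), these arcs cross finitely often. The loop thus contains an essential simple closed curve, which bounds the required disk. ∎

*Proof of Theorem 4.* By Theorem 3 and Proposition 6.1, for a residual set of controls every period map has dense periodic points and satisfies (K1)–(K3). By (K1), each periodic point is elliptic or hyperbolic. Lemma 6.3 then shows that the hyperbolic ones are dense, and Theorem 6.2 gives each of them a transverse homoclinic point.

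Transverse homoclinic points persist under perturbation. Over $\mathcal U_{\rm reg}$ there are locally finitely many branches. So the set of controls in $\mathcal U_{\rm reg}$ for which every period map has such a point is open, and we have just shown that it is dense. By the Birkhoff–Smale theorem [KH], these maps have positive topological entropy. ∎

### 6.3. Passive Scalars

*Proof of Corollary 5.* We have $\rho(t)=\rho_0\circ f_t^{-1}$, where $\rho_0$ is non-constant. By Theorem 4, there is a hyperbolic periodic point $z$ with $d\rho_0(z)\ne0$, and it has a transverse homoclinic point $y$. Let $F=f^k$ fix $z$.

First, $\rho_0$ is not constant on $W^s(z)$. If it were, $d\rho_0(z)$ would vanish on the stable direction. The points $F^{-n}(y)$ lie in $W^s(z)$ and approach $z$ along $W^u(z)$, so $d\rho_0(z)$ would vanish on the unstable direction too. Hence some regular level arc of $\rho_0$ crosses $W^s(z)$ transversely.

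The horseshoe construction [KH] gives an integer $l$ and a rectangle around $z$, crossed by the local unstable manifold of $z$, with the following property. The $F^l$-image of any arc crossing the rectangle in the unstable direction contains two disjoint arcs that do the same.

By the inclination lemma, the image of our level arc under some $F^n$ contains such a crossing arc. With the same $n$, this remains true for the nearby level arcs of $\rho_0$, whose values fill an interval $I$. At the time $t_j=k(n+lj)$, each level set $\{\rho(t_j)=a\}$ with $a\in I$ therefore has length at least $c_02^j$, where $c_0>0$. By the coarea formula,
$$\int_{\mathbb T^2}|\nabla\rho(t_j)|\,dx\ge c_0|I|\,2^j.$$
The flow is uniformly bi-Lipschitz over time intervals of length $kl$. So the exponential bound extends to all $t\ge0$. ∎
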